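\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tits}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\tr}{tr}

\title[The Deligne--Simpson problem in arbitrary characteristic]
{The Deligne--Simpson problem and multiplicative quiver varieties in arbitrary characteristic}
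\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Deligne--Simpson problem over an arbitrary algebraically closed field. More generally, for every quiver we determine when the multiplicative quiver variety is nonempty and when it has a stable point, and we prove that it is irreducible. The proof follows the method of Kraft--Procesi: in the essential case the variety is a quotient of a local complete intersection, whose dimension we estimate one arrow at a time.
\end{abstract}

\maketitle

\section{Introduction}

Let $C_1,\ldots,C_k$ be conjugacy classes in $GL_n(K)$, where $K$ is an algebraically closed field. The Deligne--Simpson problem asks: Does the equation
\begin{equation}\label{eqn:ds}
A_1A_2\cdots A_k=1,\qquad A_i\in C_i,
\end{equation}
have an \emph{irreducible} solution, meaning one with no proper nonzero invariant subspace? For $K=\C$, after work of Simpson~\cite{simpson}, Katz~\cite{katz} and Kostov~\cite{kostov}, an answer in terms of root systems was conjectured by Crawley-Boevey~\cite{cb4}. His condition was proved sufficient by Crawley-Boevey--Shaw~\cite{cbs}. It was proved necessary in 2025 by Shu~\cite{shu} and by Crawley-Boevey--Hubery~\cite{cbh}; see also Hennecart~\cite{hen}. The existence proof passes through the Riemann--Hilbert correspondence, so it gives no information about a fixed field of positive characteristic. Over such a field, middle convolution settles the rigid case~\cite{cbs}, and point counts apply to generic semisimple classes~\cite{hlrv}. To our knowledge, the general answer has not been known.

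The problem belongs to a larger family. Let $Q$ be any quiver, with vertex set $I$, and let $q\in(K^\times)^I$, $\theta\in\Z^I$ and $\alpha\in\N^I$. We study the scheme $X_{q,\theta}(\alpha)$ of $\theta$-semistable modules of dimension vector $\alpha$ over the multiplicative preprojective algebra of~\cite{cbs}. Its quotient $\cM_{q,\theta}(\alpha)$ is the \emph{multiplicative quiver variety} (see Section~\ref{sect:mqv}). Write $R_{q,\theta}$ for the set of positive roots $\beta$ with $q^\beta=\prod q_i^{\beta_i}=1$ and $\theta\cdot\beta=0$, and write $1-p$ for the Tits form. Let $\Sigma_{q,\theta}$ consist of those $\alpha\in R_{q,\theta}$ such that
\[
p(\alpha)>p(\beta_1)+\cdots+p(\beta_N)\quad\text{whenever }\alpha=\beta_1+\cdots+\beta_N,\ N\ge2,\ \beta_r\in R_{q,\theta}.
\]
We drop $\theta$ from the notation when it is zero. The expectation that $\Sigma_{q,\theta}$ governs stable points is discussed by Schedler--Tirelli~\cite[\S1.3]{st}. For general quivers this expectation, and the connectedness of $\cM_{q,\theta}(\alpha)$, appear to have been open even over $\C$. We prove both.

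\begin{thm}\label{thm:main}
Let $K$, $Q$, $q$, $\theta$ be arbitrary, and let $\alpha\ne0$.
\begin{enumerate}
\item $X_{q,\theta}(\alpha)$ has a stable point if and only if $\alpha\in\Sigma_{q,\theta}$. It is then a reduced and irreducible local complete intersection of dimension $\alpha\cdot\alpha-1+2p(\alpha)$.
\item $\cM_{q,\theta}(\alpha)$ is nonempty if and only if $\alpha$ is a sum of elements of $R_{q,\theta}$. It is then irreducible.
\end{enumerate}
\end{thm}

The classes $C_i$ determine a star-shaped quiver $Q$, a parameter $q$ and a vector $\alpha$, by a rule recalled in Section~\ref{sect:star}. For this quiver we obtain the following.

\begin{thm}\label{thm:ds}
Over any algebraically closed field, \eqref{eqn:ds} has an irreducible solution if and only if $\alpha\in\Sigma_q$. The irreducible solutions then form an irreducible variety of dimension $n^2-1+2p(\alpha)$.
\end{thm}

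\begin{exam}
Take $k=4$ and $n=2l$, and let each $C_i$ be semisimple with two eigenvalues of multiplicity $l$. Then $Q$ has type $\widetilde D_4$ and $\alpha=l\delta$. An irreducible solution exists exactly when the product of the eight eigenvalues has order $l$ in $K^\times$. In particular, no choice of eigenvalues works if the characteristic divides $l$.
\end{exam}

Our method is that of Kraft--Procesi~\cite{kp}, as organized by Achar--Henderson--Jones~\cite{ahj}. They replace a variety of matrices by a variety of chains of pairs of linear maps, of which it is a quotient. The latter is a fibre of a map $\Psi$, and one tries to show that it is a complete intersection on which $d\Psi$ is rarely degenerate. For this it is cut into pieces, and each piece is estimated by combining one estimate for each pair in the chain.

In~\cite{kp,ahj} the pieces are labelled by orbits, and they are fibre products. At a vertex where three or more arrows meet, the fibre product has to be replaced by a convolution. We therefore work over a finite field and label the pieces by irreducible characters. The contribution of a label is then again a product over the arrows, and the factor for one pair of maps can be computed exactly (Proposition~\ref{prop:pair}). This gives the dimension of every $X_{q,\theta}(\alpha)$, and also the number of components of that dimension. Both halves of Theorem~\ref{thm:main}(1) are deduced from the point count, as shown in Figure~\ref{fig:plan}. We do not use the known results over $\C$.

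\begin{figure}
\[
\xymatrix@R=14pt@C=10pt{
*+[F]{\txt{Proposition~\ref{prop:pair}}}\ar@{=>}[d] & \hbox to 3.2in{character sum for one pair of maps\hfill}\\
*+[F]{\txt{Theorem~\ref{thm:dim}}}\ar@{=>}[d] & \hbox to 3.2in{dimension and number of largest components\hfill}\\
*+[F]{\txt{Theorem~\ref{thm:exist}}}\ar@{=>}[d] & \hbox to 3.2in{stable points exist when $\alpha\in\Sigma_{q,\theta}$\hfill}\\
*+[F]{\txt{Theorem~\ref{thm:necessary}}}\ar@{=>}[d] & \hbox to 3.2in{stable points exist only when $\alpha\in\Sigma_{q,\theta}$\hfill}\\
*+[F]{\txt{Theorem~\ref{thm:irred}}} & \hbox to 3.2in{irreducibility of $\cM_{q,\theta}(\alpha)$\hfill}}
\]
\caption{}\label{fig:plan}
\end{figure}

Several other ingredients come from earlier work. The use of Kraft--Procesi chains as the legs of a star is due to Crawley-Boevey. The additive analogue of Theorem~\ref{thm:main} is in~\cite{cb1,cb2}, and we use the combinatorics of~\cite{cb1}. For $\theta=0$ and $\alpha\in\Sigma_q$, it is shown in~\cite{cbs} that $X_q(\alpha)$, \emph{if nonempty}, is a complete intersection in which simple modules are dense. Connectedness was deduced from the leading term of a character sum by Hausel--Letellier--Rodriguez-Villegas~\cite{hlrv}, for generic character varieties of punctured surfaces. Scognamiglio~\cite{sco} extended their count to nongeneric eigenvalues, and Theorem~\ref{thm:count} is a version of his formula for arbitrary quivers.

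Section~\ref{sect:review} collects facts about roots and characters, and Section~\ref{sect:pairs} treats a single pair of linear maps. The varieties are defined in Section~\ref{sect:mqv}, where Theorem~\ref{thm:ds} is reduced to Theorem~\ref{thm:main}. The next three sections study their singular locus, their dimension and their unstable strata, and end with the existence theorem. Section~\ref{sect:affine} proves the converse. Section~\ref{sect:irred} proves irreducibility and gives an application to solutions in algebraic integers.

\section{Roots, Partitions and Characters}
\label{sect:review}

This section sets up notation and records the combinatorial results that we need.

\subsection{Roots}

Let $Q$ be a finite quiver with vertex set $I$; loops and multiple arrows are allowed. We order $\Z^I$ componentwise and write $\epsilon_i$ for its coordinate vectors. Put
\[
\tits\alpha=\alpha\cdot\alpha-\sum_{a:i\to j}\alpha_i\alpha_j,\qquad
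(\alpha,\beta)=\tits{\alpha+\beta}-\tits\alpha-\tits\beta,\qquad p(\alpha)=1-\tits\alpha.
\]
A vector $\alpha>0$ is \emph{fundamental} if its support is connected and $(\alpha,\epsilon_i)\le0$ for all $i$. If $\alpha\ge0$ and $(\alpha,\epsilon_i)>0$, then $i$ is loop-free and $\alpha_i>0$. A loop-free vertex $i$ has a reflection $s_i\alpha=\alpha-(\alpha,\epsilon_i)\epsilon_i$.

The \emph{real roots} are obtained by reflections from the $\epsilon_i$ with $i$ loop-free. The \emph{imaginary roots} are obtained, up to sign, from the fundamental vectors~\cite{kac}. Every root is positive or negative and has $p\ge0$, and $s_i$ permutes the positive roots other than $\epsilon_i$.

We call a fundamental vector $\alpha$ \emph{isotropic} if $(\alpha,\epsilon_i)=0$ for all $i$ in its support. This means that the support is an extended Dynkin quiver (possibly a single loop) and that $\alpha$ is a multiple of its minimal imaginary root $\delta$. For an extended Dynkin quiver, the Tits form is positive semidefinite with radical $\Z\delta$, and the roots are the nonzero $\beta$ with $\tits\beta\le1$.

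A \emph{decomposition} of $\alpha$ is a multiset of vectors $\beta_r>0$ with sum $\alpha$. It is \emph{proper} if it has at least two terms. Every decomposition satisfies
\begin{equation}\label{eqn:decomp}
\sum_r\tits{\beta_r}-\tits\alpha=-\frac12\sum_r(\beta_r,\alpha-\beta_r).
\end{equation}

\begin{lem}[\cite{kac}]\label{lem:kac}
If $\alpha$ is fundamental and $0\le\beta\le\alpha$, then $(\beta,\alpha-\beta)\le0$. Equality forces $\beta$ to be proportional to $\alpha$; if $0<\beta<\alpha$, it also forces $\alpha$ to be isotropic.
\end{lem}
\begin{proof}
Restrict to the support of $\alpha$ and put $b_i=\beta_i/\alpha_i$. Then
\[
-(\beta,\alpha-\beta)=-\sum_i(\alpha,\epsilon_i)\,\alpha_ib_i(1-b_i)+\sum_{a:i\to j}\alpha_i\alpha_j(b_i-b_j)^2.\qedhere
\]
\end{proof}

\subsection{Bridges}

For $J\subset I$, let $\alpha_J$ be the restriction of $\alpha$ to $J$.

\begin{defn}
A \emph{bridge} for a fundamental vector $\alpha$ is a partition $J\sqcup J'$ of its support such that exactly one arrow joins the two parts, say with ends $j\in J$ and $j'\in J'$, such that $\alpha_j=1$, and such that either
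\begin{enumerate}
\item[(a)] $\alpha_{j'}=1$, or
\item[(b)] $Q|_{J'}$ is extended Dynkin, $\delta_{j'}=1$, and $\alpha_{J'}=m\delta$ with $m\ge2$.
\end{enumerate}
The \emph{vector} of the bridge is $\alpha_{J'}$ in case (a), and $\delta$ in case (b).
\end{defn}

The next statement is the case $\lambda=0$ of results of Crawley-Boevey.

\begin{thm}[{\cite[\S5 and Theorem~8.1]{cb1}}]\label{thm:cb}
Suppose that $\alpha$ is fundamental and that $(\beta,\alpha-\beta)\ge-1$ for some $0<\beta<\alpha$. Then $\alpha$ is isotropic or has a bridge.
\end{thm}

We need to know that the bridge can be matched with $\beta$.

\begin{lem}\label{lem:bridge}
If $\alpha=\beta+\gamma$ is fundamental, $\beta,\gamma\ge0$ and $(\beta,\gamma)=-1$, then $\beta$ or $\gamma$ is the vector of a bridge.
\end{lem}
\begin{proof}
We use induction on the size of the support. If $\alpha$ were isotropic, $(\beta,\gamma)=-2\tits\beta$ would be even. So there is some bridge $J\sqcup J'$. Exchanging $\beta$ and $\gamma$ if necessary, assume that $\beta_j=0$. Then
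\[
1=-(\beta_J,\gamma_J)-(\beta_{J'},\gamma_{J'})+\beta_{j'}.
\]
Attach a loop to $Q|_J$ at $j$, and in case (a) attach one to $Q|_{J'}$ at $j'$. This changes none of the three terms, and it makes $\alpha_J$ and $\alpha_{J'}$ fundamental. By Lemma~\ref{lem:kac}, each term is nonnegative. The first vanishes only if $\beta_J=0$, and the second only if $\beta_{J'}$ is proportional to $\alpha_{J'}$. So if $\beta_{j'}=1$, then $\beta$ is the vector of our bridge.

Otherwise $\beta_{j'}=0$, and $\beta$ is supported on one part $J''$. This part can be $J'$ only in case (a), because the second term is even in case (b). Let $j''\in J''$ be the end of the joining arrow, so that $\alpha_{j''}=1$ and $\beta_{j''}=0$. By induction, $\beta$ or $\gamma_{J''}$ is the vector of a bridge for $\alpha_{J''}$. In the latter case the support of that vector contains $j''$, so the bridge has type (a); after exchanging its parts, its vector is $\beta$. The part supporting $\beta$ does not contain $j''$, so it also defines a bridge for $\alpha$.
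\end{proof}

\begin{cor}\label{cor:bridge}
Let $\alpha$ be fundamental and not isotropic. If a proper decomposition satisfies $\sum p(\beta_r)\ge p(\alpha)$, then for some $r$, either $\beta_r$ or $\alpha-\beta_r$ is the vector of a bridge.
\end{cor}
\begin{proof}
If there are $N$ terms, the hypothesis says that~\eqref{eqn:decomp} is at most $N-1$. Thus some $(\beta_r,\alpha-\beta_r)$ exceeds $-2$, and it equals $-1$ by Lemma~\ref{lem:kac}.
\end{proof}

\subsection{Characters of finite general linear groups}
\label{sect:green}

We write $\lambda'_1,\lambda'_2,\ldots$ for the column lengths of a partition $\lambda$. Specializing skew Schur functions gives rational functions
\[
\sigma_{\lambda/\rho}(t)=s_{\lambda/\rho}(t^{-1},t^{-2},t^{-3},\ldots).
\]
Now let $t$ be a prime power, and put $\psi_n=\prod_{i=1}^n(t^i-1)$, so that $|GL_n(\F_t)|=t^{n(n-1)/2}\psi_n$. Let $\Phi$ be the union, over $d\ge1$, of the sets of Frobenius orbits of size $d$ of complex characters of $\F_{t^d}^\times$. For $\phi\in\Phi$, write $d_\phi$ for its size and $\chi_\phi$ for any member.

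By Green's theory (see~\cite[Chapter~IV]{mac} or~\cite{zel}), the irreducible representations $\pi_\lambda$ of $GL_n(\F_t)$ are indexed by the partition-valued functions $\lambda$ on $\Phi$ with $\sum d_\phi|\lambda(\phi)|=n$, in such a way that:
\begin{enumerate}
\item $\dim\pi_\lambda=\psi_n\prod_\phi\sigma_{\lambda(\phi)}(t^{d_\phi})$;
\item a scalar $c\in\F_t^\times$ acts on $\pi_\lambda$ by $\prod_\phi\chi_\phi(c)^{|\lambda(\phi)|}$;
\item parabolic induction is given by multiplying Schur functions, separately for each $\phi$.
\end{enumerate}
Let $U$ be the unipotent radical of either parabolic subgroup with Levi factor $GL_r\times GL_{n-r}$. By (1), (3) and Frobenius reciprocity,
\begin{equation}\label{eqn:jacquet}
\dim\Hom_{GL_r(\F_t)}(\pi_\rho,\pi_\lambda^U)=\psi_{n-r}\prod_\phi\sigma_{\lambda(\phi)/\rho(\phi)}(t^{d_\phi}).
\end{equation}

\section{Character Sums for Pairs of Linear Maps}
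\label{sect:pairs}

Here we prove the estimate for a single pair of maps. It takes the place of the bound on orbits of nilpotent pairs in~\cite[Proposition~5.3]{kp}. For partitions $\lambda$ and $\mu$, define
\[
\kappa_{\lambda\mu}(t)=\sum_\rho t^{-|\rho|}\,\frac{\sigma_{\lambda/\rho}(t)\,\sigma_{\mu/\rho}(t)}{\sigma_\lambda(t)\,\sigma_\mu(t)}.
\]
We write $f\sim g$ if $f/g\to1$ as $t\to\infty$.

\begin{lem}\label{lem:degree}
We have $t^{|\lambda|}\sigma_\lambda(t)^2\sim t^{-\sum_r(\lambda'_r)^2}$ and $\kappa_{\lambda\mu}(t)\sim t^{\sum_r\lambda'_r\mu'_r}$.
\end{lem}
\begin{proof}
Filling each column of $\lambda/\rho$ with $1,2,\ldots$ gives a semistandard tableau, and it is the only one with the least possible sum of entries. Hence $\sigma_{\lambda/\rho}\sim t^{-N}$, where $N=\sum_r\binom{\lambda'_r-\rho'_r+1}{2}$. The first claim follows. It also follows that the term of $\kappa_{\lambda\mu}$ indexed by $\rho\subset\lambda\cap\mu$ has leading coefficient $1$ and degree
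\[
\sum_r\bigl(\lambda'_r\mu'_r-(\lambda'_r-\rho'_r)(\mu'_r-\rho'_r)\bigr).
\]
This is largest exactly when $\rho=\lambda\cap\mu$.
\end{proof}

\begin{prop}\label{prop:pair}
Let $V=\F_t^m$ and $V'=\F_t^n$. Form the element
\[
c=\sum_{x,y}\bigl((1+yx)^{-1},\,1+xy\bigr)\in\C[GL(V)\times GL(V')],
\]
summing over the pairs $x:V\to V'$, $y:V'\to V$ with $1+xy$ invertible. Then $c$ acts on $\pi_\lambda\boxtimes\pi_\mu$ by the scalar
$t^{mn}\prod_\phi\kappa_{\lambda(\phi)\mu(\phi)}(t^{d_\phi})$.
\end{prop}
\begin{proof}
The element $c$ is central, so it is enough to find its trace. Fix $x$ of rank $r$, and choose bases in which $x=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$. If $y=\left(\begin{smallmatrix}g-1&b'\\b&b''\end{smallmatrix}\right)$, then
\[
1+yx=\begin{pmatrix}g&0\\b&1\end{pmatrix},\qquad 1+xy=\begin{pmatrix}g&b'\\0&1\end{pmatrix}.
\]
Here $g$ runs over $GL_r(\F_t)$, and the $mn-r^2$ entries of $b,b',b''$ are arbitrary. Averaging over $b$ and $b'$ projects onto the invariants of two unipotent radicals $U$ and $U'$. So the contribution of $x$ to the trace is
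\[
t^{mn-r^2}\,|GL_r(\F_t)|\,\dim\Hom_{GL_r(\F_t)}(\pi_\lambda^U,\pi_\mu^{U'}).
\]
The number of maps of rank $r$ is $|GL_r(\F_t)|\,\psi_m\psi_n/(\psi_r^2\psi_{m-r}\psi_{n-r})$, and $|GL_r(\F_t)|^2=t^{r^2-r}\psi_r^2$. By~\eqref{eqn:jacquet}, the trace of $c$ is
\[
t^{mn}\psi_m\psi_n\sum_\rho\prod_\phi t^{-d_\phi|\rho(\phi)|}\,\sigma_{\lambda(\phi)/\rho(\phi)}(t^{d_\phi})\,\sigma_{\mu(\phi)/\rho(\phi)}(t^{d_\phi}).
\]
Dividing by $\dim\pi_\lambda\dim\pi_\mu$ gives the result.
\end{proof}

\section{Multiplicative Quiver Varieties}
\label{sect:mqv}

We now define the varieties, recall the reflection functors, and explain why Theorem~\ref{thm:main} implies Theorem~\ref{thm:ds}.

\subsection{Definitions}

Fix a total order on the arrows of $Q$. For $\alpha>0$, let $V_i=K^{\alpha_i}$, $V=\bigoplus V_i$ and $G_\alpha=\prod GL(V_i)$. Let $Y_\alpha$ be the smooth variety of tuples $(x_a,y_a)$, with one pair of linear maps
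\[
\xymatrix{V_i\ar@/^/[r]^{x_a}&V_j\ar@/^/[l]^{y_a}}
\]
for each arrow $a:i\to j$, such that every $1+x_ay_a$ is invertible. We regard $x_a$ and $y_a$ as endomorphisms of $V$, and define
\[
\Psi:Y_\alpha\to G^1_\alpha=\Bigl\{g\in G_\alpha\Bigm|\prod\det g_i=1\Bigr\},\qquad
\Psi(x,y)=\prod_a(1+x_ay_a)(1+y_ax_a)^{-1}.
\]
The group $G^1_\alpha$ is smooth of dimension $\alpha\cdot\alpha-1$ in every characteristic.

\begin{defn}
Regard $q$ as a central element of $G_\alpha$. Let $X_q(\alpha)$ be the scheme-theoretic fibre $\Psi^{-1}(q)$; it is empty unless $q^\alpha=1$. Its points are called \emph{$q$-modules}, or just \emph{modules}, of dimension $\alpha$.
\end{defn}

Submodules and homomorphisms are those of representations of the double of $Q$. A module of dimension $\alpha$ is \emph{$\theta$-semistable} if $\theta\cdot\alpha=0$ and the dimension $\beta$ of every proper nonzero submodule satisfies $\theta\cdot\beta\le0$. It is \emph{stable} if these inequalities are strict. The semistable modules form an abelian category whose simple objects are the stable ones. For $\theta=0$, stable means simple.

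Let $X_{q,\theta}(\alpha)\subset X_q(\alpha)$ be the semistable locus, and let $\cM_{q,\theta}(\alpha)$ be its invariant-theoretic quotient by $G_\alpha$. The points of the quotient correspond to isomorphism classes of direct sums of stable modules~\cite{king}. If $i$ is loop-free and $q_i=1$, there is a unique module $S_i$ of dimension $\epsilon_i$.

For a $G_\alpha$-stable constructible set $Z\subset X_q(\alpha)$, we put
\[
\sdim Z=\dim Z-\dim G_\alpha,\qquad [Z]_t=|Z(\F_t)|/|G_\alpha(\F_t)|,
\]
the latter when $Z$ is defined over $\F_t$. Thus $[Z]_t$ counts modules over $\F_t$ up to isomorphism, each weighted by the inverse order of its automorphism group. We use the same notation for other sets with an action of $G_\alpha$ or of $G_\beta\times G_\gamma$.

\begin{lem}\label{lem:special}
Given $K,q,\theta,\alpha$ and a finite set $B\subset\Z^I$, there is a parameter $\bar q$ over a finite field such that:
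\begin{enumerate}
\item for $\beta\in B$, we have $\bar q^\beta=1$ if and only if $q^\beta=1$;
\item geometrically, $X_{\bar q,\theta}(\alpha)$ and $X_{q,\theta}(\alpha)$ have the same dimension and the same number of components of that dimension, and one has a stable point if and only if the other does.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A\subset K$ be the ring generated by the $q_i^{\pm1}$ and by the inverses of the nonzero $q^\beta-1$ with $\beta\in B$. The semistable and stable loci are schemes of finite type over $A$. The data in (2) are constant on a dense open subset of $\Spec A$~\cite[\S9]{ega}. Take any closed point of that subset.
\end{proof}

\subsection{Review of middle convolution}

For a loop-free vertex $i$, define $s_iq$ by the rule $(s_iq)^\beta=q^{s_i\beta}$. The following equivalence is given by explicit linear algebra, and is valid over any field.

\begin{thm}[{\cite[Theorem~1.7]{cbs}}]\label{thm:mc}
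If $i$ is loop-free and $q_i\neq1$, there is an equivalence from $q$-modules to $s_iq$-modules which acts on dimensions by $s_i$.
\end{thm}

Under the same hypotheses $\epsilon_i\notin R_q$, so $s_i$ induces bijections $R_q\to R_{s_iq}$ and $\Sigma_q\to\Sigma_{s_iq}$.

\subsection{Star-shaped quivers}
\label{sect:star}

Given the classes $C_i$, choose $\xi_{i1},\ldots,\xi_{iw_i}\in K^\times$ such that $\prod_j(A-\xi_{ij})=0$ for $A\in C_i$. Let $Q$ have a central vertex $0$, vertices $[i,j]$ for $1\le j<w_i$, and arrows $[i,j]\to[i,j-1]$, where $[i,0]=0$. Order the arrows into $0$ by $i$. For $A_i\in C_i$, put
\[
\alpha_0=n,\quad\alpha_{[i,j]}=\operatorname{rank}\prod_{l\le j}(A_i-\xi_{il}),\quad
q_0=\prod_i\xi_{i1}^{-1},\quad q_{[i,j]}=\xi_{ij}/\xi_{i,j+1}.
\]
These ranks determine the Jordan form of $A_i$. The deduction below is that of~\cite[\S8]{cbs}.

\begin{proof}[Proof of Theorem~\ref{thm:ds}, assuming Theorem~\ref{thm:main}]
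Let $x_{ij},y_{ij}$ be the maps for the arrow leaving $[i,j]$, and set $x_{iw_i}=y_{iw_i}=0$. Put $A_{i,j-1}=\xi_{ij}(1+x_{ij}y_{ij})$ and $A_i=A_{i0}$. The equation $\Psi=q$ says that
\[
A_1\cdots A_k=1,\qquad A_{ij}=\xi_{ij}(1+y_{ij}x_{ij})\quad(1\le j<w_i).
\]
In particular, $x_{ij}$ and $y_{ij}$ intertwine $A_{ij}$ and $A_{i,j-1}$.

Suppose that all $x_{ij}$ are injective and all $y_{ij}$ are surjective. Then the $x$'s identify $V_{[i,j]}$ with the image of $\prod_{l\le j}(A_i-\xi_{il})$, and $y_{ij}$ becomes $\xi_{ij}^{-1}A_i-1$. Hence $A_i\in C_i$. Conversely, every solution of~\eqref{eqn:ds} arises from exactly one orbit of such modules under $H=\prod_{j\ge1}GL(V_{[i,j]})$, and this orbit is free. An invariant subspace of $V_0$ is the central part of the submodule it generates. A submodule with central part $0$ or $V_0$ is zero or everything. So such a module is simple if and only if $(A_i)$ is irreducible.

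Finally, every simple module of dimension $\alpha$ is of this kind. Indeed, $\ker x_{ij}$ and its successive images under $y_{i,j+1},y_{i,j+2},\ldots$ form a submodule with zero central part, and the argument for $y_{ij}$ is dual. So the irreducible solutions are the $H$-orbits of simple points of $X_q(\alpha)$, and Theorem~\ref{thm:main}(1) applies.
\end{proof}

\section{The Singular Locus of $X_q(\alpha)$}
\label{sect:sing}

In this section we compute the cokernel of $d\Psi$, and use it to control extensions of modules. The results through~\eqref{eqn:ext} are essentially in~\cite{cbs}; we give proofs in the form that we need.

\begin{prop}\label{prop:diff}
At a point $M\in Y_\alpha$, the annihilator of the image of $d\Psi\cdot\Psi^{-1}$, for the trace form on $\bigoplus\End(V_i)$, is $\End(M)$.
\end{prop}
\begin{proof}
First consider a single arrow. Put $u=1+xy$, $v=1+yx$, $g=uv^{-1}$ and $w=yu^{-1}=v^{-1}y$. For $\xi\in\bigoplus\End(V_i)$, put $\xi'=u^{-1}\xi u$. Then
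\[
\tr(\xi\,dg\,g^{-1})=\tr\bigl((w\xi-\xi'w)\,dx\bigr)+\tr\bigl((u^{-1}\xi x-x\xi'v^{-1})\,dy\bigr).
\]
This vanishes if $\xi$ commutes with $x$ and $y$. Conversely, suppose that it vanishes. Then $w\xi=\xi'w$. Since $u^{-1}=1-xw$ and $v^{-1}=1-wx$, the second coefficient gives $\xi x=x\xi'$. So $\xi$ commutes with $xw$, hence with $u$, and $\xi'=\xi$. Therefore $\xi$ commutes with $x$ and with $y=wu$.

In general $d\Psi\cdot\Psi^{-1}=\sum_a\ell_a(dg_a\,g_a^{-1})\ell_a^{-1}$, where $\ell_a=\prod_{b<a}g_b$. If $\xi$ commutes with the maps for all arrows $b<a$, then it commutes with $\ell_a$. The result follows by induction on $a$.
\end{proof}

\begin{cor}\label{cor:smooth}
The map $\Psi:Y_\alpha\to G^1_\alpha$ is smooth at every stable point. The stable locus of $X_{q,\theta}(\alpha)$ is empty or smooth with $\sdim=2p(\alpha)-1$. Every component of $X_{q,\theta}(\alpha)$ has $\sdim\ge2p(\alpha)-1$.
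\end{cor}
\begin{proof}
A stable module has only scalar endomorphisms, and $\dim Y_\alpha-\dim G^1_\alpha=\alpha\cdot\alpha-1+2p(\alpha)$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $N\in X_q(\beta)$ and $N'\in X_q(\gamma)$. The block triangular points of $X_q(\beta+\gamma)$ with submodule $N$ and quotient $N'$ form a vector space of dimension
\[
\beta\cdot\gamma-(\beta,\gamma)+\dim\Hom(N,N').
\]
\end{lem}
\begin{proof}
There are $2\beta\cdot\gamma-(\beta,\gamma)$ off-diagonal entries. The $\beta\cdot\gamma$ off-diagonal entries of $\Psi$ depend linearly on them, through the corresponding block of $d\Psi$ at $N\oplus N'$. By Proposition~\ref{prop:diff}, the cokernel of this block is dual to the opposite block $\Hom(N,N')$ of $\End(N\oplus N')$.
\end{proof}

The split extensions form a subspace of dimension $\beta\cdot\gamma-\dim\Hom(N',N)$, so
\begin{equation}\label{eqn:ext}
\dim\Ext^1(N',N)=\dim\Hom(N,N')+\dim\Hom(N',N)-(\beta,\gamma).
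\end{equation}

\begin{lem}\label{lem:family}
Let $\cA\subset X_q(\beta)\times X_q(\gamma)$ be a constructible set, stable under $G_\beta\times G_\gamma$, on which $\dim\Hom(N,N')\le h$. Let $E$ be the set of pairs $(M,N)$, where $M\in X_q(\beta+\gamma)$ and $N$ is a submodule with $(N,M/N)\in\cA$. Then
\[
\sdim E\le\sdim\cA-(\beta,\gamma)+h,\qquad [E]_t\le t^{h-(\beta,\gamma)}[\cA]_t,
\]
the latter if $\cA$ is defined over $\F_t$. Both are equalities if $h=0$.
\end{lem}
\begin{proof}
We have $E=G_{\beta+\gamma}\times^PE_0$, where $P$ is the block triangular subgroup and $E_0\to\cA$ has the fibres described in Lemma~\ref{lem:ext}. The unipotent radical of $P$ has dimension $\beta\cdot\gamma$.
\end{proof}

\section{Point Counts and the Dimension Formula}
\label{sect:count}

We next assemble the sums of Section~\ref{sect:pairs} into a count of the points of $X_{q,\theta}(\alpha)$, and extract its leading term.

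Let $F(t;z)$ be a power series in variables $z$ with constant term $1$, defined for $t$ in a set closed under taking powers. Define $\Log F$ by either of the equivalent formulas
\[
\log F(t;z)=\sum_{r\ge1}\frac1r(\Log F)(t^r;z^r),\qquad
(\Log F)(t;z)=\sum_{r\ge1}\frac{\mu(r)}r\log F(t^r;z^r),
\]
where $\mu$ is the M\"obius function. For an $I$-tuple of partitions $\lambda=(\lambda^i)$, put
\[
P_\lambda(t)=\prod_it^{|\lambda^i|}\sigma_{\lambda^i}(t)^2\prod_{a:i\to j}\kappa_{\lambda^i\lambda^j}(t),\qquad
P(t;z)=\sum_\lambda P_\lambda(t)\prod_iz_i^{|\lambda^i|}.
\]
Define rational functions $L_\beta(t)$, depending only on $Q$, by
\[
(t-1)\Log P=\sum_{\beta>0}L_\beta(t)z^\beta.
\]

\begin{thm}\label{thm:count}
Let $q\in(\F_t^\times)^I$, and put $F_{q,\theta}=1+\sum_{\alpha>0}t^{\tits\alpha}[X_{q,\theta}(\alpha)]_t\,z^\alpha$. Then
\[
\Log F_{q,\theta}=\sum_{q^\beta=1,\ \theta\cdot\beta=0}L_\beta(t)z^\beta.
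\]
\end{thm}
\begin{proof}
First let $\theta=0$, and write $G=G_\alpha(\F_t)$. The number of points of $X_q(\alpha)$ is the coefficient of $q$ in $\prod_ac_a\in\C[G]$, where $c_a=\sum(1+x_ay_a)(1+y_ax_a)^{-1}$. On an irreducible representation $\pi=\boxtimes\pi_i$, the element $c_a$ acts by the scalar $c_a(\pi)$ of Proposition~\ref{prop:pair}. This includes the case of a loop at $i$: apply the proposition to $\pi_i\boxtimes\pi_i$ and multiply the two tensor factors. Writing $\pi(q)$ for the scalar by which $q$ acts, Fourier inversion gives
\[
[X_q(\alpha)]_t=\sum_\pi\Bigl(\frac{\dim\pi}{|G|}\Bigr)^2\pi(q)^{-1}\prod_ac_a(\pi).
\]
By Section~\ref{sect:green}, after multiplication by $t^{\tits\alpha}$ each summand is a product over $\Phi$, and
\[
F_q=\prod_{\phi\in\Phi}P\bigl(t^{d_\phi};(\chi_\phi(q_i)^{-1}z_i^{d_\phi})_{i\in I}\bigr).
\]
Hence
\[
\log F_q=\sum_\phi\sum_{e\ge1}\frac1e\sum_\beta\frac{L_\beta(t^{ed_\phi})}{t^{ed_\phi}-1}\,\chi_\phi(q^\beta)^{-e}z^{ed_\phi\beta}.
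\]
Each character of $\F_{t^r}^\times$ is, in a unique way, the composite of a norm map with a member of some $\phi$ with $r=ed_\phi$. Its restriction to $\F_t^\times$ is then $\chi_\phi^e$. So
\[
\log F_q=\sum_{r\ge1}\frac1r\sum_\beta L_\beta(t^r)z^{r\beta}\cdot\frac1{t^r-1}\sum_\chi\chi(q^\beta)^{-1},
\]
where $\chi$ runs over all characters of $\F_{t^r}^\times$. The last factor is $1$ if $q^\beta=1$, and $0$ otherwise.

For general $\theta$, use the Harder--Narasimhan filtration for the slope $\theta\cdot\beta/\sum\beta_i$. Its first step $N\subset M$ satisfies $\Hom(N,M/N)=0$. Lemma~\ref{lem:family} and the identity $\tits{\beta+\gamma}-(\beta,\gamma)=\tits\beta+\tits\gamma$ show that $F_q$ is the product, over all slopes, of the analogous series for the semistable modules of that slope. Thus $\Log F_{q,\theta}$ is the part of $\Log F_q$ of slope zero.
\end{proof}

\begin{prop}\label{prop:leading}
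If $\alpha$ is a positive root, then $L_\alpha\sim t^{p(\alpha)}$. Otherwise $L_\alpha=0$.
\end{prop}
\begin{proof}
For a tuple $\lambda$, let $\beta_r\in\N^I$ list the lengths of the $r$th columns of the $\lambda^i$. Lemma~\ref{lem:degree} gives
\begin{equation}\label{eqn:termdeg}
P_\lambda\sim t^{-\sum_r\tits{\beta_r}}.
\end{equation}
We argue by induction on $\sum\alpha_i$. For a loop-free vertex $i$ we have $L_{\epsilon_i}=t/(t-1)$, so assume that $\alpha$ is not such an $\epsilon_i$.

\textbf{Case 1:} $\alpha$ is fundamental and not isotropic. The coefficient of $z^\alpha$ in $\Log P$ is a finite linear combination of products of functions $P_\lambda(t^e)$. By~\eqref{eqn:termdeg}, each product has degree $-\sum\tits{\beta_r}$ for some decomposition of $\alpha$. Only one term gives the decomposition that is not proper: this is $P_\lambda(t)$ with $\lambda^i=(1^{\alpha_i})$, which has coefficient $1$. All other terms have smaller degree, by~\eqref{eqn:decomp} and Lemma~\ref{lem:kac}.

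\textbf{Case 2:} $\alpha=n\delta$ is isotropic. Restrict $Q$ to the support of $\alpha$. As $t\to\infty$, $P_\lambda$ tends to $1$ if every $\beta_r$ is a multiple of $\delta$, and to $0$ otherwise. So $P$ tends to $\prod_{m\ge1}(1-z^{m\delta})^{-1}$, and $\Log P$ tends to $\sum_{m\ge1}z^{m\delta}$. Hence $L_{n\delta}\sim t$.

\textbf{Case 3:} $\alpha$ is not fundamental. The group $\Z^I/\Z\alpha$ has cyclic torsion, so it embeds in $\C^\times$. By Lemma~\ref{lem:special}, there is a parameter $q$ over a finite field with $q^\alpha=1$, and with $q^\beta\ne1$ for all $\beta$ in any prescribed finite subset of $\Z^I\setminus\Z\alpha$. Let that subset contain all $0<\beta<\alpha$. Then Theorem~\ref{thm:count} gives
\[
L_\alpha(t)=t^{\tits\alpha}[X_q(\alpha)]_t
\]
for infinitely many $t$. If the support of $\alpha$ is disconnected, then $X_q(\alpha)$ is empty and $\alpha$ is not a root. Otherwise $(\alpha,\epsilon_i)>0$ for some $i$. Then $q_i\ne1$, so Theorem~\ref{thm:mc} applies. If $s_i\alpha\notin\N^I$, then again $X_q(\alpha)$ is empty and $\alpha$ is not a root. If $s_i\alpha\in\N^I$, let the subset also contain $s_i\beta$ for all $0<\beta<s_i\alpha$. We obtain $L_\alpha=L_{s_i\alpha}$, and the induction hypothesis applies.
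\end{proof}

If $\alpha$ has a decomposition into elements of $R_{q,\theta}$, let $\bar p(\alpha)$ be the maximum of $\sum p(\beta_r)$ over all such decompositions.

\begin{thm}\label{thm:dim}
Over any algebraically closed field, $X_{q,\theta}(\alpha)$ is nonempty if and only if $\alpha$ is a sum of elements of $R_{q,\theta}$. In that case
\[
\sdim X_{q,\theta}(\alpha)=\bar p(\alpha)-\tits\alpha,
\]
and the number of components of this dimension equals the number of decompositions attaining $\bar p(\alpha)$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:special}, we may assume that $q$ is defined over a finite field. Then $F_{q,\theta}$ is the product over $\beta\in R_{q,\theta}$ of the series $\exp\sum_rL_\beta(t^r)z^{r\beta}/r$. The coefficient of $z^{m\beta}$ in this series is asymptotic to $t^{mp(\beta)}$. So $t^{\tits\alpha}[X_{q,\theta}(\alpha)]_t$ is zero if there is no decomposition. Otherwise it is asymptotic to $ct^{\bar p(\alpha)}$, where $c$ is the number of maximizing decompositions. This holds over all finite extensions of the field, so the Lang--Weil estimate~\cite{lw} completes the proof.
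\end{proof}

\section{Stratifications and Dimension Estimates}
\label{sect:strata}

The aim of this section is to bound the locus of semistable modules that are not stable, and so to produce stable ones. The use of socle filtrations is adapted from~\cite{cb3,cbs}. Composition factors and socles are taken in the category of semistable modules.

For a stable module $S$ of dimension $\beta$, let $Z_S(m)\subset X_{q,\theta}(m\beta)$ be the set of modules whose composition factors are all isomorphic to $S$. We call such modules \emph{isotypic}.

\begin{lem}\label{lem:isotypic}
If $p(\beta)\ge1$ and $m\ge1$, then $\sdim Z_S(m)\le(p(\beta)-1)m(m-1)-1$. If $p(\beta)=1$ and $S$ is defined over $\F_t$, then $[Z_S(m)]_t\le c_m/t$, where $c_m$ depends only on $m$.
\end{lem}
\begin{proof}
Stratify $Z_S(m)$ according to the layers $S^{m_1},S^{m_2},\ldots$ of the socle filtration. The orbit of $S^{m_1}$ has $\sdim=-m_1^2$. If $N$ is the socle of $M$, then $\dim\Hom(N,M/N)=m_1m_2$. Repeated use of Lemma~\ref{lem:family} bounds the $\sdim$ of the stratum by
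\[
-\sum_rm_r^2+\sum_rm_rm_{r+1}+(2p(\beta)-2)\sum_{r<s}m_rm_s.
\]
The first two sums together are at most $-1$, and $2\sum_{r<s}m_rm_s\le m(m-1)$. When $p(\beta)=1$, the same lemma bounds the weighted count of the stratum by $t^{\sum m_rm_{r+1}}/\prod|GL_{m_r}(\F_t)|$.
\end{proof}

\begin{thm}\label{thm:exist}
If $\alpha\in\Sigma_{q,\theta}$, then $X_{q,\theta}(\alpha)$ is a reduced and irreducible local complete intersection with $\sdim=2p(\alpha)-1$, and its stable locus is dense.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:dim}, $X=X_{q,\theta}(\alpha)$ has $\sdim=2p(\alpha)-1$, with one component of that dimension. By Corollary~\ref{cor:smooth} it has no smaller component. So $X$ is irreducible, and it is a local complete intersection because it is open in a fibre of $\Psi$ and has the expected dimension.

Suppose that $M\in X$ is not isotypic. Choose a stable submodule $S$, and let $N$ be the largest semistable submodule whose composition factors are all isomorphic to $S$. Then $0\ne N\ne M$ and $\Hom(N,M/N)=0$. Let $\beta,\gamma$ be the dimensions of $N$ and $M/N$. By Lemma~\ref{lem:family} and Theorem~\ref{thm:dim}, the set of such $M$ has $\sdim$ at most $\bar p(\beta)+\bar p(\gamma)-\tits\alpha$. Its codimension in $X$ is therefore at least $p(\alpha)-\bar p(\beta)-\bar p(\gamma)>0$.

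Now suppose that $M\in Z_S(m)$, with $\alpha=m\beta$ and $m\ge2$. Put $e=p(\beta)-1$, so that $p(\alpha)=1+m^2e$. Since $\alpha$ is a root, $e\ge0$. If $e=0$, Corollary~\ref{cor:smooth} and Theorem~\ref{thm:dim} give $\bar p(\beta)\ge1$. Then $\bar p(\alpha)\ge m>p(\alpha)$, which is impossible. So $e\ge1$. The isomorphism class of $S$ depends on $2p(\beta)=2e+2$ parameters. By Lemma~\ref{lem:isotypic}, the union of the sets $Z_S(m)$ has codimension at least
\[
(2m^2e+1)-(2e+2)-\bigl(em(m-1)-1\bigr)=e(m^2+m-2)\ge4.
\]

Thus the stable locus is dense. It is smooth, and a generically reduced local complete intersection is reduced.
\end{proof}

The proof also gives a normality statement of the kind found in~\cite{kp,ahj}.

\begin{cor}
Suppose that $\alpha\in R_{q,\theta}$, and that $p(\alpha)\ge2+\sum p(\beta_r)$ for every proper decomposition into elements of $R_{q,\theta}$. Then $X_{q,\theta}(\alpha)$ and $\cM_{q,\theta}(\alpha)$ are normal.
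\end{cor}
\begin{proof}
The singular locus of $X_{q,\theta}(\alpha)$ has codimension at least $2$, so Serre's criterion applies. Normality passes to the quotient.
\end{proof}

\section{Extended Dynkin Quivers and Nonexistence}
\label{sect:affine}

We turn to the converse of Theorem~\ref{thm:exist}. As in~\cite{cb1}, it comes down to two statements about extended Dynkin quivers. We prove both by showing that there is no room for a further component. Until the proof of Theorem~\ref{thm:necessary}, we take $\theta=0$.

If $Q$ is extended Dynkin and $q^\delta$ has finite order $l$, we write $\eta=l\delta$. Any proper decomposition of $\eta$ into elements of $R_q$ consists of real roots, so $\eta\in\Sigma_q$. Hence the simple modules of dimension $\eta$ form a nonempty smooth variety with $\sdim=1$.

\begin{prop}\label{prop:isotropic}
In this situation, there is no simple module of dimension $m\eta$ with $m\ge2$.
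\end{prop}
\begin{proof}
Suppose that there is one. Since $\Psi$ is smooth at simple points, the same holds for all $q'$ in a dense open subset of the irreducible variety $\{q'\mid q'^\delta=q^\delta\}$. So we may assume that the only $0<\beta\le m\eta$ with $q^\beta=1$ are multiples of $\eta$. By Lemma~\ref{lem:special}, we may also assume that $K$ is the algebraic closure of a finite field containing the $q_i$. Let $t$ run over the powers of the size of that field. We keep only the terms $z^\beta$ with $\beta\le m\eta$; thus we work with series in $w=z^\eta$, modulo $w^{m+1}$.

Let $\cS$ be the set of isomorphism classes of simple modules of dimension at most $m\eta$. Let $\cS(t)$ be the subset fixed by the Frobenius map of $\F_t$. By Lang's theorem, these are the classes defined over $\F_t$. Each has weighted count $1/(t-1)$, so $|\cS(t)|=O(t^2)$ by Corollary~\ref{cor:smooth}. For $S\in\cS(t)$ of dimension $n\eta$, put
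\[
F_S(t;w)=1+\sum_{r\ge1}[Z_S(r)]_t\,w^{rn}.
\]
By~\eqref{eqn:ext}, there are no extensions between distinct members of $\cS$. So every module of dimension at most $m\eta$ is canonically a direct sum of isotypic modules. For a module over $\F_t$, the summands in one Frobenius orbit of size $d$ amount to one isotypic module over $\F_{t^d}$. Therefore
\[
\log F_q(t;w)=\sum_{S\in\cS}\frac1{d_S}\log F_S(t^{d_S};w^{d_S})=\sum_{r\ge1}\frac1r\sum_{S\in\cS(t^r)}(\Log F_S)(t^r;w^r),
\]
where $d_S$ is the size of the Frobenius orbit of $S$. That is, $\Log F_q=\sum_{S\in\cS(t)}\Log F_S$.

By Lemma~\ref{lem:isotypic}, $\Log F_S=F_S-1+O(t^{-2})$ coefficientwise, uniformly in $S$. Let $Z\subset X_q(m\eta)$ be the constructible set of all isotypic modules. Comparing coefficients of $w^m$ gives
\[
[Z]_t=L_{m\eta}(t)+O(1)\sim t.
\]
So $\sdim Z=1$, and the closure of $Z$ has only one component of that dimension. The simple modules form an open subset of $Z$ with $\sdim=1$. To reach a contradiction, it remains to find a set of nonsimple modules in $Z$ with $\sdim\ge1$.

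Let $g=\eta\cdot\eta$. The simple locus of $X_q(\eta)$ is smooth of dimension $g+1$, so its $K[\varepsilon]/(\varepsilon^m)$-points form a smooth variety of dimension $m(g+1)$. Such a point is a module $M\in Z_S(m)$ with an endomorphism $\varepsilon$, where $S=M/\varepsilon M$. Impose the open condition that $M/\varepsilon^2M$ is a nonsplit extension. This can be satisfied, because $\dim\Ext^1(S,S)=2$ and tangent vectors to a smooth variety lift to all orders.

The socle of $M$ is then $\ker\varepsilon\cong S$. Indeed, the socle is $\varepsilon$-stable, so if it were larger it would contain $\ker\varepsilon^2\cong M/\varepsilon^2M$. Hence $\dim\End(M)\le m$, and the nilpotent endomorphisms of $M$ form a set of dimension at most $m-1$. The centralizer of $\varepsilon$ in $G_{m\eta}$ has dimension $mg$. So the conjugates of our pairs $(M,\varepsilon)$ form a variety with $\sdim=m(g+1)-mg=m$. Forgetting $\varepsilon$ leaves a set with $\sdim\ge1$, as required.
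\end{proof}

The components in the next proof are analogous to those of the almost-commuting variety of Gan--Ginzburg~\cite{gg}.

\begin{prop}\label{prop:framed}
Let $Q$ be obtained from an extended Dynkin quiver by adding a vertex $j$, and one arrow between $j$ and a vertex $j'$ with $\delta_{j'}=1$. Suppose that $q^\delta=q_j=1$. Then $S_j$ is a composition factor of every module of dimension $\alpha=m\delta+\epsilon_j$.
\end{prop}
\begin{proof}
We have $p(\alpha)=m$. Consider a decomposition $\alpha=(\beta+\epsilon_j)+\sum\gamma_r$ into roots. Then
\[
p(\beta+\epsilon_j)=\beta_{j'}-\tits\beta\le\beta_{j'},\qquad p(\gamma_r)\le(\gamma_r)_{j'},
\]
so the total is at most $m$. Equality requires $\beta$ to be a multiple of $\delta$, and each $\gamma_r$ to be either $\delta$ or a real root vanishing at $j'$. These real roots would add up to a multiple of $\delta$ vanishing at $j'$, so there are none. Hence at most $m+1$ decompositions give equality, and $\epsilon_j+\delta+\cdots+\delta$ is one of them. By Theorem~\ref{thm:dim} and Corollary~\ref{cor:smooth}, $X_q(\alpha)$ has at most $m+1$ components, all with $\sdim=2m-1$.

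We now exhibit them, using Lemma~\ref{lem:family} with $h=0$ three times. Let $D_s$ be the set of direct sums of $s$ pairwise nonisomorphic simple modules of dimension $\delta$. There are no extensions between such simple modules, and their sum has finitely many submodules, so $\sdim D_s=s$.

Next consider modules with a submodule $N\in D_s$ and quotient $S_j$. For fixed $N$, Lemma~\ref{lem:ext} gives a sum of $s$ lines, one for each summand of $N$. The module is generated by $V_j$ exactly when all $s$ coordinates are nonzero. The modules so obtained form a set $E_s$ with $\sdim=s-1+s=2s-1$.

Finally, let $Z_s$ be the set of modules with a submodule in $E_s$ and quotient in $D_{m-s}$, these two having no common composition factor. The submodule is the one generated by $V_j$, so it is unique, and
\[
\sdim Z_s=(2s-1)+(m-s)+(m-s)=2m-1.
\]
The constructible sets $Z_0,\ldots,Z_m$ are disjoint, so their union is dense in $X_q(\alpha)$. Having a subquotient of dimension $\epsilon_j$ is a closed condition, because flag varieties are complete, and it holds on each $Z_s$.
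\end{proof}

\begin{lem}\label{lem:cases}
Let $Q$ be arbitrary, and suppose that $X_q(\alpha)\ne\varnothing$. Then one of the following holds.
\begin{enumerate}
\item For some $i$, we have $(\alpha,\epsilon_i)>0$ and $q_i\ne1$.
\item Some $S_i$ is a composition factor of every module of dimension $\alpha$.
\item The support of $\alpha$ is a disjoint union of nonempty sets $J$ and $J'$, such that each composition factor of each module of dimension $\alpha$ is supported on $J$ or on $J'$.
\item $\alpha$ is isotropic.
\item $\alpha\in\Sigma_q$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $M\in X_q(\alpha)$. If $(\alpha,\epsilon_i)>0$ and $q_i=1$, then~\eqref{eqn:ext} gives a nonzero map between $M$ and $S_i$, so (2) holds. If the support is disconnected, (3) holds. So we may assume that $\alpha$ is fundamental and that (4) and (5) fail. As $\alpha\in R_q$, Corollary~\ref{cor:bridge} gives a bridge $J\sqcup J'$ whose vector $\nu$ satisfies $q^\nu=1$.

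Let $x,y$ be the maps for the joining arrow. Multiply together the determinants of the equations $\Psi_i=q_i$ for $i\in J'$. The arrows inside $J'$ cancel, leaving $\det(1+xy)=1$. Since $\dim V_j=1$, the composite $V_j\to V_{j'}\to V_j$ is zero. For a bridge of type (a) this gives $x=0$ or $y=0$, and (3) follows.

For type (b), it shows that the restriction of $M$ to $Q|_{J'}$ and the joining arrow is a module as in Proposition~\ref{prop:framed}. That module has submodules $N_1\subset N_2$ with $N_2/N_1=S_j$. Then $N_1$ and $N_2+\bigoplus_{i\in J}V_i$ are submodules of $M$, and the quotient of the second by the first has dimension $\alpha_J$. Again (3) follows.
\end{proof}

\begin{thm}\label{thm:necessary}
If $X_{q,\theta}(\alpha)$ has a stable point, then $\alpha\in\Sigma_{q,\theta}$.
\end{thm}
\begin{proof}
For $\theta=0$ we use induction on $\sum\alpha_i$, following the cases of Lemma~\ref{lem:cases}. In case (1), apply Theorem~\ref{thm:mc}. In case (2), $\alpha=\epsilon_i\in\Sigma_q$. Case (3) is impossible. In case (4), $\alpha=\eta\in\Sigma_q$ by Proposition~\ref{prop:isotropic}.

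For general $\theta$, put $q'_i=q_ic^{\theta_i}$, where $c\in K^\times$. For all but finitely many $c$,
\begin{equation}\label{eqn:twist}
q'^\beta=1\iff q^\beta=1\text{ and }\theta\cdot\beta=0\qquad(0<\beta\le\alpha).
\end{equation}
Stability is an open condition on $Y_\alpha$, and $\Psi$ is smooth at stable points. So for all but finitely many $c$ there is a $\theta$-stable $q'$-module of dimension $\alpha$. By~\eqref{eqn:twist}, the dimension $\beta$ of any submodule has $\theta\cdot\beta=0$, so this module is simple. Hence $\alpha\in\Sigma_{q'}$, which by~\eqref{eqn:twist} means that $\alpha\in\Sigma_{q,\theta}$.
\end{proof}

Theorems~\ref{thm:exist} and~\ref{thm:necessary} together prove Theorem~\ref{thm:main}(1), and hence Theorem~\ref{thm:ds}.

\section{Irreducibility and Integral Solutions}
\label{sect:irred}

The nonemptiness criterion in Theorem~\ref{thm:main}(2) is part of Theorem~\ref{thm:dim}. For irreducibility we need the canonical decomposition of~\cite{cb2}; compare~\cite{st} for the multiplicative setting. It follows quickly from what we have proved.

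\begin{prop}\label{prop:canon}
If $\alpha$ is a sum of elements of $R_{q,\theta}$, then it has a decomposition into elements of $\Sigma_{q,\theta}$ of which every other such decomposition is a refinement.
\end{prop}
\begin{proof}
By~\eqref{eqn:twist}, we may take $\theta=0$. By Theorem~\ref{thm:main}(1), the decompositions in question are the lists of dimensions of composition factors of the points of $X_q(\alpha)$, which is nonempty. Use induction on $\sum\alpha_i$ and Lemma~\ref{lem:cases}. In cases (1), (2) and (3), the claim reduces to the claims for $s_i\alpha$, for $\alpha-\epsilon_i$, and for $\alpha_J$ and $\alpha_{J'}$, respectively. Case (5) is trivial.

In case (4), restrict to the support and write $\alpha=m\eta$. We show that every decomposition refines $\eta+\cdots+\eta$. By induction on $m$, it suffices to find some of its terms with sum $\eta$. We may assume that all the terms are real roots.

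If $\beta\in\Sigma_q$ is real, then $\beta-\eta$ is a root. It is not positive, by the definition of $\Sigma_q$, so $\eta-\beta\in R_q$. Thus there are finitely many such $\beta$, and each occurs in a decomposition of $\eta$ into real elements of $\Sigma_q$. For distinct $\beta,\beta'$ we have $(\beta,\beta')\le0$, by~\eqref{eqn:ext}. Join them when $(\beta,\beta')\neq0$, and let $C$ be a connected component of the resulting graph which meets our decomposition.

Consider any decomposition of a multiple of $\eta$ into real elements of $\Sigma_q$. Since $\eta$ is in the radical, the multiplicities of the elements of $C$ form a null vector of the Gram matrix of $C$. This matrix is indecomposable and positive semidefinite, with nonpositive entries off the diagonal. So its integral null vectors are the multiples of a single positive vector $(c_\beta)$. The sum $\nu=\sum c_\beta\beta$ satisfies $\tits\nu=0$ and $q^\nu=1$, so it is a positive multiple of $\eta$. Since $C$ meets a decomposition of $\eta$ itself, $\nu=\eta$. Our decomposition contains each $\beta\in C$ at least $c_\beta$ times, as required.
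\end{proof}

\begin{thm}\label{thm:irred}
Every nonempty $\cM_{q,\theta}(\alpha)$ is irreducible.
\end{thm}
\begin{proof}
Let $\alpha=\sum\beta_r$ be the decomposition of Proposition~\ref{prop:canon}. Direct sum defines a morphism $\prod_rX_{q,\theta}(\beta_r)\to\cM_{q,\theta}(\alpha)$, whose source is irreducible by Theorem~\ref{thm:exist}. Every point of the target is represented by a direct sum of stable modules. By Theorem~\ref{thm:necessary} and Proposition~\ref{prop:canon}, these can be grouped into modules of dimensions $\beta_r$. So the morphism is surjective.
\end{proof}

To conclude, we note that knowing the answer in every characteristic gives new information over $\C$ as well. Let $\overline\Z$ be the ring of algebraic integers.

\begin{cor}
Suppose that the classes $C_i\subset GL_n(\C)$ are unipotent and that~\eqref{eqn:ds} has an irreducible solution. Then it has a solution in $GL_n(\overline\Z)$ whose reduction modulo every maximal ideal is irreducible and has the same Jordan types.
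\end{cor}
\begin{proof}
Here $q=1$, so the condition $\alpha\in\Sigma_q$ does not depend on the field. The simple locus of $X_q(\alpha)$ is a scheme $U$ over $\Z$. It is smooth by Corollary~\ref{cor:smooth}, and its geometric fibres are nonempty and irreducible by Theorem~\ref{thm:main}. Rumely's theorem~\cite[Th\'eor\`eme~1.7]{mb} states that a separated irreducible scheme of finite type which surjects onto $\Spec\Z$, with geometrically irreducible generic fibre, has a $\overline\Z$-point. Apply the construction of Section~\ref{sect:star} to such a point of $U$.
\end{proof}

\begin{thebibliography}{HLRV}

\bibitem[AHJ]{ahj} P.~N.~Achar, A.~Henderson and B.~F.~Jones, \emph{Normality of orbit closures in the enhanced nilpotent cone}, Nagoya Math. J. \textbf{203} (2011), 1--45.

\bibitem[CB1]{cb1} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

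\bibitem[CB2]{cb2} W.~Crawley-Boevey, \emph{Decomposition of Marsden--Weinstein reductions for representations of quivers}, Compositio Math. \textbf{130} (2002), 225--239.

\bibitem[CB3]{cb3} W.~Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. \textbf{325} (2003), 55--79.

\bibitem[CB4]{cb4} W.~Crawley-Boevey, \emph{Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity}, Publ. Math. IH\'ES \textbf{100} (2004), 171--207.

\bibitem[CBH]{cbh} W.~Crawley-Boevey and A.~Hubery, \emph{The Deligne--Simpson problem}, arXiv:2509.11998.

\bibitem[CBS]{cbs} W.~Crawley-Boevey and P.~Shaw, \emph{Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem}, Adv. Math. \textbf{201} (2006), 180--208.

\bibitem[GG]{gg} W.~L.~Gan and V.~Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006), 26439.

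\bibitem[Gr]{ega} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[HLRV]{hlrv} T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Arithmetic harmonic analysis on character and quiver varieties}, Duke Math. J. \textbf{160} (2011), 323--400; \emph{II}, Adv. Math. \textbf{234} (2013), 85--128.

\bibitem[He]{hen} L.~Hennecart, \emph{The Deligne--Simpson problem via 2-Calabi--Yau categories}, arXiv:2604.06991.

\bibitem[Kac]{kac} V.~G.~Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. \textbf{56} (1980), 57--92.

\bibitem[Kat]{katz} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.

\bibitem[Ki]{king} A.~D.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

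\bibitem[Ko]{kostov} V.~P.~Kostov, \emph{The Deligne--Simpson problem---a survey}, J. Algebra \textbf{281} (2004), 83--108.

\bibitem[KP]{kp} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. \textbf{53} (1979), 227--247.

\bibitem[LW]{lw} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Ma]{mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem[MB]{mb} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 161--179.

\bibitem[ST]{st} T.~Schedler and A.~Tirelli, \emph{Symplectic resolutions for multiplicative quiver varieties and character varieties for punctured surfaces}, arXiv:1812.07687.

\bibitem[Sc]{sco} T.~Scognamiglio, \emph{Cohomology of non-generic character stacks}, J. \'Ec. polytech. Math. \textbf{11} (2024).

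\bibitem[Sh]{shu} C.~Shu, \emph{The tame Deligne--Simpson problem}, arXiv:2509.11841.

\bibitem[Si]{simpson} C.~T.~Simpson, \emph{Products of matrices}, in Differential geometry, global analysis, and topology, CMS Conf. Proc. 12, Amer. Math. Soc., 1991, 157--185.

\bibitem[Ze]{zel} A.~V.~Zelevinsky, \emph{Representations of finite classical groups}, Lecture Notes in Math. 869, Springer, 1981.

\end{thebibliography}

\end{document}
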